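# A Sharp Threshold for Bootstrap Percolation among Random Obstacles in Three and More Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

How many obstacles does it take to stop bootstrap percolation? Let each site of $\mathbb Z^d$ be initially occupied with probability $p$ and permanently closed with probability $q$, and let any other site become occupied once it has $d$ occupied neighbours. For every $d\ge3$ we find a constant $\lambda_d\in(0,\infty)$ such that, as $p\to0$, the final density tends to $1$ if $q/p^d$ has a limit below $\lambda_d$, and to $0$ if it has a limit above $\lambda_d$. This confirms a prediction of Ding, Yang and Zhuang in these dimensions. The constant is the critical intensity of a Poisson model of pinned surfaces. The same proof locates the switching field of the zero-temperature random field Ising model up to $o(\varepsilon^2)$, where $\varepsilon$ is the strength of the disorder.

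# 1 Introduction

Suppose that everything outside an octant of $\mathbb Z^3$ is occupied, and that a site needs three occupied neighbours. The corner of the octant has three, so it is taken, and the rest follows. A closed site at the corner stops this. The protection is only temporary, since an initially occupied site on an edge destroys that edge, and one is met after about $1/p$ steps. To survive, each edge must first run into the octant of another closed site. In dimension $d$ this suggests that growth stops when a cube of side $1/p$ contains many closed sites, that is, when $q/p^d$ is large.

We show that the change takes place at a single value of $q/p^d$ (Theorem 3.1). Let $p_c(q)$ be the infimum of the densities $p$ that produce an infinite occupied cluster. Then for every $d\ge3$,

$$\lim_{q\to0}\,p_c(q)\,q^{-1/d}=\lambda_d^{-1/d}\in(0,\infty). \tag{1}$$

## 1.1 Pollution and its Applications

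Without closed sites, any $p>0$ fills the lattice (van Enter (1987), Schonmann (1992)). Gravner and McDonald (1997) introduced the polluted model and showed that in the plane the transition has $q$ of order $p^2$. For $d=3$, Gravner, Holroyd and Sivakoff (2021) proved growth when $q=o(p^3/\log^3(1/p))$ and blocking when $q\ge Cp^2$. Ding, Yang and Zhuang (2024) proved blocking when $q\ge Cp^d$, in every dimension. They list the corresponding growth statement as open for $d\ge4$, even at the level of the exponent, and they suggest that the limit (1) exists.

They also report work in progress by Gravner, Hartarsky, Holroyd, Sivakoff and Szabó. It concerns the estimate $p_c(q)=q^{1/d+o(1)}$ and the conjecture of Morris (2017) that thresholds below $d$ tolerate a fixed density of closed sites. A form of that conjecture is one of our tools (Lemma 3.6). For $d=3$ it is the theorem of Gravner and Holroyd (2019). We prove it for all $d$ to keep the paper self-contained, and claim no priority for it.

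The interest of Ding, Yang and Zhuang comes from the hysteresis model of Sethna et al. (1993). For $d=2,3$ and weak disorder they show that most spins flip at the field $2\sqrt d/(1+\sqrt d)+o(1)$. Theorem 3.2 gives this field up to $o(\varepsilon^2)$ for all $d\ge3$. We do not compute $\lambda_d$, and we do not decide whether the magnetization jumps at fixed disorder.

## 1.2 Pinning and convexity

For growth we use the scheme by which Menshikov, Rybnikov and Volkov (1999) show that iterated convex hulls of Poisson holes cover the plane. A nucleus is enlarged one shell at a time, each shell uses fresh randomness, and the failure probabilities are summable. Many trial centres then make success likely, and a block argument finishes the proof. In our setting each shell is itself a polluted model of lower dimension, as in the induction of Schonmann (1992). The holes left in a shell must also be repaired before the next one is added.

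The main difficulty is to show that this scheme works right up to the point where blocking begins. If growth fails, the front is pinned along a Lipschitz surface, which is nearly flat at most places and scales. We deduce that flat pinned pieces occur with probability close to one. A nonlinear change of each coordinate then bends a flat piece into a convex cap, at an arbitrarily small cost in intensity. Caps overlap like tiles and support one another, so they confine the growth.

Several other ideas are borrowed. Protection by orthants and the comparison with threshold two come from Gravner, Holroyd and Sivakoff (2021), and the merging of boxes from Aizenman and Lebowitz (1988). Proposition 3.8 is a weak form of a theorem of Dorronsoro (1985), and our use of it resembles the proof by Chayes (1995) that fractal percolation has no directed paths. The sorting of defects by scale goes back to Gács (1986). Proposition 3.11 is in the spirit of Balister, Bollobás, Morris and Smith (2024).

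# 2 Pinning Percolation Models

Throughout, $d\ge3$, $|\cdot|$ is the maximum norm and $\mathbf 1=(1,\dots,1)$. Inequalities between vectors are coordinatewise. The *upper* neighbours of $v$ are the sites $v+e_i$, and the *lower* ones are $v-e_i$.

**Definition 2.1** *In the polluted model, sites are independently seeds with probability $p$, closed with probability $q$, and empty otherwise. Seeds are occupied from the start and closed sites never are. An empty site becomes occupied when it has at least $d$ occupied neighbours.*

**Definition 2.2** *In the spin model, the $h_v$ are independent standard Gaussians and all spins start at minus. At field $M$ and disorder $\varepsilon$, a spin with $k$ plus neighbours turns to plus if $2k-2d+M+\varepsilon h_v\ge0$.*

A closed site $x$ can protect more than one shape. An *option* is a non-empty set $J\subseteq\{1,\dots,d\}$, and it stands for the set $\bigcup_{j\in J}\{v\le x-e_j\}$. The edges of this set parallel to $e_i$ lie on the lines $x-z+\mathbb Ze_i$ with $z\in X_i(J)$, where

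$$X_i(J)=\{0\}\ \text{ if } i\in J,\qquad X_i(J)=\{e_j:j\in J\}\ \text{ if } i\notin J .$$

An edge is destroyed by a seed on it or next to it, so we put

$$X_i^+(J)=X_i(J)\cup\{z+e_k:\ z\in X_i(J),\ k\ne i\}.$$

**Definition 2.3** *Pins are the points of a Poisson process of intensity $\lambda$ in $\mathbb R^d$. Each pin carries independent mean-one exponential marks $E_{i,z}$, for $1\le i\le d$ and $z\in\bigcup_JX_i^+(J)$. The $i$-th tip of the pin $x$ under option $J$ is*

$$x-\Big(\min_{z\in X_i^+(J)}E_{i,z}\Big)e_i .$$

*A pin covers a point if it exceeds that point strictly in every coordinate. A set $S$ of pins holds $x$ if, under some option, every tip of $x$ is covered by a pin of $S$.*

**Definition 2.4** *A set $S$ of pins in $[0,R]^d$ is anchored at $z\in[0,R]^d$ if each $x\in S$ satisfies $x\ge z$ and has an option with the following property: for every $i$, the $i$-th tip is covered by a pin of $S$ or has $i$-th coordinate less than $z_i+1$. Let $\rho_R$ be the supremum of $|x-z|$ over all such $z$, $S$ and $x\in S$ (zero if there are none), and set*

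$$\lambda_d=\sup\{\lambda:\ \rho_R/R\to0\text{ in probability as }R\to\infty\}.$$

*Define $\lambda_d'$ in the same way for pins with a single option, whose tips are $x-E_{i,0}e_i$.*

**Definition 2.5** *Let $\gamma,r>0$, and let $u$ satisfy $\sum u_i=1$ and $u_i\ge\gamma$. A $(\gamma,u,r)$-cap is a set $S$ of pins in $[-2r,2r]^d$ that has a pin within distance $\gamma r/100$ of the origin and holds every $x\in S$ with $\langle u,x\rangle>-\gamma r$.*

Adding pins cannot decrease $\rho_R$ or destroy a cap.

The tips of a closed site $x$ are defined like those of a pin, with $E_{i,z}$ replaced by the least $s\ge3$ for which $x-z-se_i$ is a seed. When working in a cube $\Lambda$, we compute tips as if the outside of $\Lambda$ carried independent seeds of density $p/(1-q)$.

**Lemma 2.6** *Let $q=\lambda p^d$ and $p\to0$, and let $\Lambda$ be a lattice cube of side at most $2p^{-1}\log^2(1/p)$. There is a coupling under which, with probability tending to one:*

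*(a) the closed sites of $\Lambda$ correspond bijectively to the pins in $p(\Lambda+[0,1)^d)$, and multiplication by $p$ takes each closed site and each tip to within $p^{3/4}$ of its counterpart;*

*(b) for distinct closed $x,y\in\Lambda$, each coordinate of $y$ differs by more than $p^{-1/3}$ from that coordinate of $x$ and of every tip of $x$;*

*(c) no seed and no site outside $\Lambda$ is within distance $10d$ of a closed site of $\Lambda$.*

*In particular, the covering relations in the two models agree.*

*Proof.* Bernoulli and Poisson variables of mean $q$ can be coupled to differ with probability at most $q^2$, and $|\Lambda|q^2\to0$. The expected number of closed sites is at most a power of $\log(1/p)$. First moment bounds therefore give (c) and the part of (b) that compares $y$ with $x$.

Condition on closed sites separated in this way. Since $d\ge3$, the half-lines $\{x-z-se_i:s\ge3\}$ are disjoint and contain no closed site of $\Lambda$. Their first seeds occur at independent values $s=2+\lceil E_{i,z}/p'\rceil$, where the $E_{i,z}$ are exponential and $p'=-\log(1-p/(1-q))=p+O(p^2)$. This gives (a). Each value of $s$ has probability at most $2p$, which gives the rest of (b). □

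# 3 Percolation among closed sites

**Theorem 3.1** *For every $d\ge3$ we have $0<\lambda_d<\infty$. Fix $\lambda>0$ and let $p\to0$ in the polluted model.*

*1) If $\lambda<\lambda_d$ and $q\le\lambda p^d$, then the origin belongs to an infinite cluster of eventually occupied sites with probability tending to $1$.*

*2) If $\lambda>\lambda_d$ and $q\ge\lambda p^d$, then the origin is eventually occupied with probability tending to $0$, and for small $p$ there is a.s. no infinite occupied cluster.*

**Theorem 3.2** *For every $d\ge3$ we have $0<\lambda_d'<\infty$. Put $c_d=2\sqrt d/(1+\sqrt d)$ and*

$$M=c_d+\frac{\varepsilon^2}{2\sqrt d}\Big((d-1)\log\frac1\varepsilon+t\Big),\qquad t_d=\log\frac{(2\pi)^{(d-1)/2}(2-c_d)^d}{c_d\,\lambda_d'} .$$

*As $\varepsilon\to0$, the probability that the spin at the origin ends at plus tends to $1$ if $t>t_d$, and to $0$ if $t<t_d$.*

Theorem 3.1 follows from four lemmas. The first two concern blocking.

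**Lemma 3.3** *We have $\lambda_d>0$. For each $\lambda>\lambda_d$ there is $\gamma>0$ such that the supremum over $u$ and $r$ of the probability of a $(\gamma,u,r)$-cap equals $1$.*

**Lemma 3.4** *For all $\gamma,\eta>0$ there is $\beta>0$ with the following property. Suppose that, for some $\lambda,u,r$, a $(\gamma,u,r)$-cap exists with probability greater than $1-\beta$. Then for $q=\lambda p^d$ and small $p$, the origin is eventually occupied with probability less than $\eta$, and a.s. all occupied clusters are finite.*

The other two concern growth. Tile $\mathbb Z^d$ by *blocks* of side $N=8\lceil\log^2(1/p)/(8p)\rceil$. A block is *full* if all its non-closed sites farther than $N/10$ from its corners are occupied. It is *good* if:

(A) its closed sites are farther than $10$ from one another and from its complement;

(B) for any $d-1$ faces orthogonal to distinct axes, the process run inside the block makes it full, once we occupy those outside neighbours of the faces that are farther than $N/9$ from the corners.

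**Lemma 3.5** *If $\lambda<\lambda_d$ and $q=\lambda p^d$, then a block is good with probability tending to $1$ as $p\to0$.*

**Lemma 3.6** *Give the sites of $\mathbb Z^d$ i.i.d. states. A site is bad with probability $\beta$ and good otherwise, and a good site is a nucleus with positive probability. Nuclei are occupied, and a good site becomes occupied when it has occupied neighbours along $d-1$ distinct axes. Then the probability that the origin lies in an infinite occupied cluster tends to $1$ as $\beta\to0$, uniformly in the density of nuclei.*

*Proof of Theorem 3.1.* By monotonicity take $q=\lambda p^d$. Part 2 follows from Lemmas 3.3 and 3.4.

For part 1, place the origin at the centre of a block, and call a block a nucleus if it consists of seeds. Blocks have i.i.d. states, and nuclei are good and full. A good block with good, full neighbours along $d-1$ axes becomes full. By (A), an infinite path of good, full blocks carries an infinite occupied cluster containing their non-closed centres. Lemmas 3.5 and 3.6 now give part 1.

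It remains to show $\lambda_d<\infty$. Take $\gamma=1/(4d)$, $u=\mathbf 1/d$ and $r=1$. A cap is formed by a pin close to $0$ with all marks greater than $2$, together with pins close to the $d$ points $-e_i+\frac1{2d}\sum_{k\ne i}e_k$. Such pins exist with probability tending to $1$ as $\lambda\to\infty$. If $\lambda_d$ were infinite, Lemma 3.4 would contradict part 1. □

## 3.1 Proof of Lemma 3.3

For a set $S$ of pins write $D(S)=\{v\in\mathbb R^d:v\le x\text{ for some }x\in S\}$.

**Proposition 3.7** *We have $\lambda_d>0$. Moreover, for each $\lambda$ there is $c\in(0,1/4]$ such that the following holds with probability tending to $1$ as $R\to\infty$. All marks in $[0,R]^d$ are at most $\log^2R$, and whenever $S$ is anchored at $z$, $z'\ge z$ and $t\ge\sqrt R$,*

$$z'+te_i\in D(S)\ \Longrightarrow\ z'+ct\mathbf 1\in D(S). \tag{2}$$

*Proof.* Let $a(x)$ be the largest mark of $x$. Then $\nu=\mathsf E e^{a(x)/2}$ is finite, which gives the bound on the marks. A *$j$-chain* is a sequence of pins in which the successor of each pin $x$ covers $x-a(x)e_j$. All coordinates except the $j$-th increase along a chain, so its pins are distinct. For a chain from $x$ to $y$ put $T=x_j-y_j$ and $\Delta_l=y_l-x_l$.

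Choose positive numbers $\alpha_l$, $l\ne j$, with $\prod\alpha_l\ge4\nu\lambda$, and give the chain the weight $\exp(T/2-\sum_{l\ne j}\alpha_l\Delta_l)$. By the Mecke formula, the expected total weight of the $n$-step chains starting in $[0,R]^d$ is

$$\lambda R^d\Big(2\nu\lambda\Big/\prod_{l\ne j}\alpha_l\Big)^n\le\lambda R^d2^{-n}.$$

By Markov's inequality, with probability tending to one all these chains satisfy

$$T/2\le\sum_{l\ne j}\alpha_l\Delta_l+(d+1)\log R. \tag{3}$$

If $\lambda$ is small, take all $\alpha_l=1/4$. Let $x$ have the largest coordinate sum in a set $S$ anchored at $z$. Follow a $j$-chain in $S$ from $x$ until it reaches a pin $y$ with $y_j\le z_j+1+\log^2R$. The choice of $x$ gives $\sum_{l\ne j}\Delta_l\le T$, so $T=O(\log R)$ by (3). This holds for each $j$, so $|x-z|=O(\log^2R)$. By the choice of $x$ the same bound holds for all pins of $S$. Hence $\rho_R=O(\log^2R)$ and $\lambda_d>0$.

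For general $\lambda$, use (3) for each pair $j\ne k$, with $\alpha_k$ a large constant $\alpha$ and the other $\alpha_l$ equal to $1/(8d)$. Suppose $z'+te_i\in D(S)$. Let $b\ge t$ be the largest value of $|x-z'|$ over pins $x\in S$ with $x\ge z'$, and choose $x$ and $j$ with $x_j-z_j'=b$. Follow a $j$-chain in $S$ from $x$ to the first pin $y$ with $y_j<z_j'+b/2$.

Then $y_j\ge z_j'+b/4$, so $y\ge z'$. Thus all $\Delta_l\le b$, while $T\ge b/2$. By (3), $\Delta_k\ge b/(16\alpha)$ for every $k\ne j$. Hence $y\ge z'+cb\mathbf 1$ with $c=\min(1/4,1/(16\alpha))$. □

**Proposition 3.8** *For $\delta'>0$ there are integers $m\ge2$ and $j_1$ with the following property. Let $\varphi$ be $1$-Lipschitz on a cube of side $s_0$ in $\mathbb R^{d-1}$, and let $j_0\ge0$. Then there is $j\in[j_0,j_0+j_1)$ such that, on at least half of the subcubes of side $s=s_0m^{-j}$, the function $\varphi$ is within $\delta's$ of an affine function that agrees with it at the centre.*

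*Proof.* There are $m$ and $\zeta>0$ such that a cube has the stated property whenever the averages of $\nabla\varphi$ over its $m^{d-1}$ subcubes have variance at most $\zeta$. Otherwise, rescale counterexamples with $m\to\infty$ and $\zeta\to0$ to the unit cube, and take a uniform limit. The limit has constant weak gradient, so it is affine, a contradiction.

The averages of $\nabla\varphi$ over successive subdivisions form a martingale. Its squared increments have total expectation at most $d$. If $j_1\ge2d/\zeta$, one of $j_1$ consecutive increments has mean square at most $\zeta/2$. Markov's inequality finishes the proof. □

Let $U=\{u:\sum u_i=1,\ u_i\ge c/2\}$. A *$(\delta,u,r)$-patch at $w$* is a set $S$ of pins in $w+[-2r,2r]^d$ such that:

- $\langle u,x-w\rangle\le\delta r$ for all $x\in S$;
- some pin of $S$ is within $\delta r$ of $w$;
- $S$ holds all its pins in $w+[-r,r]^d$.

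**Proposition 3.9** *If $\lambda>\lambda_d$, then for all $\delta,\beta\in(0,1)$ there are $u\in U$ and $r>0$ such that a $(\delta,u,r)$-patch at $0$ exists with probability greater than $1-\beta$.*

*Proof.* Suppose that, for some $\delta$ and $\beta$, all these probabilities are at most $1-\beta$. We show that $\rho_R/R\to0$ in probability, contrary to $\lambda>\lambda_d$.

*Flat places are rare.* Let $K$ be a large integer. For $s>0$ put $r=s/(100K)$, and for $u\in U$ choose a vector $v(u)\perp u$ with $|v(u)|=1$. Given $o\in\mathbb R^d$, take a net of mesh $\delta r/8$ in $o+[-s,s]^d$ and a net of $\ell^1$-mesh $\delta/(100K)$ in $U$. Call $o$ *$s$-flat* if, for some points $w^*,u^*$ of these nets, there are $(\delta,u^*,r)$-patches at all the points

$$w^*+5rk\,v(u^*),\qquad k=1,\dots,K. \tag{4}$$

These $K$ events concern disjoint cubes. Hence $o$ is $s$-flat with probability at most $C(\delta)K^{2d}(1-\beta)^K$. Fix $K$ so that this is less than $12^{-20}$. Note that $s$-flatness depends only on the pins within $2s$ of $o$.

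*A large anchored set produces flat places.* Fix $\delta'>0$, small in terms of $c$, $\delta$ and $K$. Fix also $\eta>0$ and $j_0$, and let $R$ be large. Assume the event of Proposition 3.7, and let $S$ be anchored at $z$ with a pin at distance at least $\eta R$ from $z$. By (2), $z+c\eta R\mathbf 1\in D(S)$.

Write points of $\mathbb R^d$ as $y+t\mathbf 1$ with $y_d=0$. Then $D(S)=\{t\le\varphi(y)\}$, where

$$\varphi(y)=\max_{x\in S}\min_i(x_i-y_i)$$

is $1$-Lipschitz. In the $y$-space take the grid of side $s_0=c\eta R/10$, and let $Q$ be the grid cube containing the projection of $z$. The graph of $\varphi$ over $Q$ lies above $z+8s_0\mathbf 1$. Consequently $S$ holds all its pins within distance $s_0$ of that graph.

Apply Proposition 3.8 on $Q$. Consider a subcube of side $s$ and centre $y_0$ on which $\varphi$ is nearly affine. Put $w=y_0+\varphi(y_0)\mathbf 1$ and $h=\delta's$. There is $u$ with $\sum u_i=1$ such that, within distance $s/4$ of $w$,

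$$\{\langle u,x-w\rangle\le-h\}\subseteq D(S)\subseteq\{\langle u,x-w\rangle\le h\}. \tag{5}$$

Apply (2) with $t=s/8$ and $z'=w-h\mathbf 1-te_i$. Together with (5) this gives $u_i\ge c-16\delta'$, so $u\in U$.

Now let $z'$ be any point within $s/8$ of $w$ with $\langle u,z'-w\rangle\ge-2h$. Every pin $x\in S$ with $x\ge z'$ is within $6h/c$ of $z'$. Indeed, the segment from $z'$ to $x$ lies in $D(S)$, and $\langle u,\cdot\rangle$ grows along it at rate at least $c/2$.

Let $S'$ be the set of maximal pins of $S$. Those within $s/5$ of $w$ satisfy $|\langle u,x-w\rangle|\le h$ by (5), and all their marks are less than $h$. The preceding observation has two consequences within distance $s/10$ of $w$.

- Each point $w'$ of the hyperplane $\langle u,x-w\rangle=0$ is within $7h/c$ of $S'$. To see this, take $z'=w'-h\mathbf 1$.
- Each pin of $S'$ is held by pins of $S'$ within $7h/c$ of it. To see this, take for $z'$ each of its tips.

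Let $o=y_0+s\lfloor\varphi(y_0)/s\rfloor\mathbf 1$, and take the net points $w^*,u^*$ nearest to $w,u$. The points (4) are within $\delta r/4$ of the hyperplane. We chose $\delta'$ small, so $7h/c\le\delta r/4$. Therefore the pins of $S'$ within $2r$ of any point (4) form a $(\delta,u^*,r)$-patch there. Thus $o$ is $s$-flat.

*Counting.* Put $n=s_0/s=m^j$. In some row of $n$ subcubes of $Q$, at least half of the points $o$ are $s$-flat. The integers $\lfloor\varphi(y_0)/s\rfloor$ change by at most one along the row. So there are at most $Cn^{d-1}3^n$ possible sequences of points $o$, where $C$ does not depend on $R$ or $j$.

Points of such a sequence whose indices agree modulo $10$ are $s$-flat independently. Among any $n/2$ indices, at least $n/20$ agree modulo $10$. Hence

$$\limsup_{R\to\infty}\mathsf P(\rho_R>\eta R)\le\sum_{n\ge m^{j_0}}Cn^{d-1}\,3^n\,2^n\,12^{-n}.$$

The right side tends to $0$ as $j_0\to\infty$. □

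*Proof of Lemma 3.3.* Fix $\lambda_d<\lambda_0<\lambda$, and let $c$ be the constant for $\lambda_0$. Choose $\kappa\in(0,1/8)$ with

$$\lambda_0\Big(\frac{1+4\kappa}{1-4\kappa}\Big)^d\le\lambda .$$

Put $\gamma=\kappa c/8$ and $\delta=\gamma/100$. At intensity $\lambda_0$, Proposition 3.9 gives $u$ and $r$ for which a $(\delta,u,r)$-patch $S$ at $0$ is as likely as we wish. Move all pins of $[-2r,2r]^d$, without changing their marks, by the map

$$\Phi(x)_i=\frac{x_i-\kappa x_i^2/r}{1+4\kappa}.$$

Each coordinate map has derivative between $(1-4\kappa)/(1+4\kappa)$ and $1$. The image is therefore a marked Poisson process of intensity at most $\lambda$, and we may realize it inside the process of intensity $\lambda$.

A pin $y$ covers $x-ae_i$ exactly when $y_k>x_k$ for $k\ne i$ and $x_i-y_i<a$. Increasing $1$-Lipschitz coordinate maps preserve these inequalities. So $\Phi(S)$ holds $\Phi(x)$ for all $x\in S$ with $|x|\le r$. For the other pins of $S$,

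$$\langle u,\Phi(x)\rangle\le\frac{\delta r-\kappa cr/2}{1+4\kappa}\le-\gamma r .$$

Since $|\Phi(x)|\le|x|$, the set $\Phi(S)$ is a $(\gamma,u,r)$-cap. □

## 3.2 Defects of successive generations

Consider a stationary random set of *bad* sites in $\mathbb Z^d$, with finite range of dependence and density at most $\beta$. Put $L_{-1}=0$, $L_0=A$ and $L_{k+1}=2^kAL_k$ for $k\ge0$. The integer $A$ is large in terms of $d$, the range, and the finitely many values of $b$ used below.

Let $Y_0$ be the bad set. Let $Y_{k+1}$ consist of those $x\in Y_k$ for which some $x'\in Y_k$ satisfies $L_k<|x-x'|\le L_{k+1}/4$. The event $x\in Y_k$ is determined within distance $L_k/3$ of $x$. Hence $\pi_k=\mathsf P(0\in Y_k)$ satisfies $\pi_{k+1}\le L_{k+1}^d\pi_k^2$, and so

$$\pi_k\le(C_A\beta)^{2^k}. \tag{6}$$

The set $Y_k\setminus Y_{k+1}$ splits into classes of diameter at most $L_k$, more than $L_{k+1}/4$ apart. The lexicographically first site of each class is a *defect of generation $k$*. Its *$b$-zone* is the cube of radius $bL_k$ around it. Let $O(b)$ be the union of all $b$-zones.

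By (6), for small $\beta$ all bad sites a.s. lie in $O(1)$, and $\mathsf P(0\in O(b))\to0$ as $\beta\to0$.

**Proposition 3.10** *Let $k\ge-1$ and $\theta=160b^2/A$. The displacement of any finite walk with steps of length at most $b$ is the sum of*

- *some number $n$ of its steps, each starting outside the $b$-zones of generations at most $k$, and*
- *an error of length at most $\theta n+8bL_k$.*

*Proof.* We use induction on $k$, with $\theta_k=80b^2\sum_{i=0}^kL_i/L_{i+1}\le\theta$ in place of $\theta$. The case $k=-1$ is trivial.

Follow the walk. Whenever it meets a zone of generation $k$, cut out everything up to its last visit to that zone, together with the next step if there is one. Suppose $m$ parts are cut out. Each has displacement at most $3bL_k$. Apply the induction hypothesis to the $m+1$ remaining pieces. The total error is at most

$$\theta_{k-1}n+4bL_km+bL_k .$$

Each piece between two cuts has displacement at least $L_{k+1}/5$, so it contributes at least $L_{k+1}/(20b)$ to $n$. Thus $m\le1+20bn/L_{k+1}$, and the claim follows. □

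We record two consequences.

First, for small $\beta$ all components of $O(b)$ are a.s. finite. Indeed, a path in $O(b)$ from the origin must meet a zone of generation greater than $k$ before it leaves the cube of radius $8bL_k$. By (6), the probability that such a zone meets this cube tends to $0$ as $k\to\infty$.

Second, call a path *monotone* if, after reflecting some axes, all its steps are among $e_1,\dots,e_d$. On such a path the number of steps is the coordinate sum of the displacement. So, for a monotone path of $n$ steps,

$$\#\{\text{steps starting in $b$-zones of generations}\le k\}\le d(\theta n+8bL_k). \tag{7}$$

**Proposition 3.11** *Let $u\ge0$ with $\sum u_i=1$, and let $C\ge1$ be an integer. Put $b=4C+6$ and*

$$W=\{w\in\mathbb Z^d:|w|\le C,\ \langle u,w\rangle\le-1\}.$$

*There is a set $G\supseteq\mathbb Z^d\setminus O(b)$, disjoint from $O(1)$, such that every $g\in G$ satisfies $g+W\subseteq G$ or $g-W\subseteq G$.*

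*Proof.* Consider walks that start outside $O(b)$ and obey the following rule. On entering the $b$-zone of a defect $x$ at a site $g$, the walk labels the zone $-W$ if $\langle u,g-x\rangle\ge0$, and $W$ otherwise. Each step is an arbitrary element of the label of the lowest-generation zone containing the current site, or of $W$ if there is no such zone. Let $G$ be the set of sites visited by these walks. Only disjointness from $O(1)$ needs proof.

Suppose a walk comes within $L_k$ of a defect $x$ of generation $k$. Let $\Delta$ be its displacement since it last entered the zone of $x$, and assume by symmetry that the label is $-W$. Then

$$|\Delta|\ge(b-2)L_k,\qquad\langle u,\Delta\rangle\le L_k .$$

By Proposition 3.10 for generation $k-1$, the vector $\Delta$ is a sum of $n$ elements of $-W$ and an error of length at most $n/2+L_k$. The second inequality gives $n\le4L_k$. Hence $|\Delta|\le(4C+3)L_k$, which contradicts the first. □

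## 3.3 Proof of Lemma 3.4

Put $n=\lfloor\gamma r/(100p)\rfloor$ and divide $\mathbb Z^d$ into *cells* $ng+[0,n)^d$. Write $o=n(g+3\cdot\mathbf 1)$. An *upper cap* for $g$ is a set $S$ of closed sites within $300n/\gamma$ of $o$, with options $J(x)$, such that:

- some site of $S$ is within $3n/2$ of $o$;
- if $x\in S$ and $\langle u,x-o\rangle>-10n$, then each tip $t$ of $x$ under $J(x)$ satisfies $t+3\cdot\mathbf 1\le y$ for some $y\in S$.

Its *shelter* is

$$\{v:\ \langle u,v-o\rangle>-10n,\ \ v\le x-e_j\text{ for some }x\in S,\ j\in J(x)\}.$$

The shelter contains the cell $g$. Since $u_i\ge\gamma$, it extends only a bounded number of cells from $g$. Each lower neighbour of a sheltered site is either sheltered or in a cell of $g+W$, where $W$ is as in Proposition 3.11 with $C=C(\gamma)$. *Lower caps* and their shelters are defined by reflection through the centre of the cell.

The *window* of $g$ is a concentric cube of $C'(\gamma)$ cells per side, chosen to contain all these sets with a margin of one cell. Call $g$ bad unless it has an upper cap and a lower cap, and its window contains none of the following:

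(i) $d+1$ seeds forming a set of diameter at most $4d$;

(ii) a seed within $10d$ of a closed site;

(iii) two seeds within $3d$ of a single site on an axis-parallel line through a closed site.

The window has $O(p^{-d})$ sites, so each of (i)–(iii) has probability $O(p)$. By Lemma 2.6, $g$ is bad with probability at most $3\beta$ for small $p$. The range of dependence, measured in cells, depends only on $\gamma$.

Take $G$ from Proposition 3.11. For $g\in G$ choose the shelter of an upper cap if $g+W\subseteq G$, and of a lower cap otherwise. Let $V$ be the union of the chosen shelters. It contains all the cells of $G$.

Regard the seeds of $V$ as one-point boxes. Repeatedly replace two boxes at $\ell^1$-distance at most $2$ by the smallest box containing both. A box built from $k$ seeds has $\ell^1$-diameter at most $2(k-1)$. A first box with more than $d$ seeds would have at most $2d$, contrary to (i). So the merging stabilizes locally. Let $\Gamma$ be the union of the final boxes. Every site outside $\Gamma$ has at most one neighbour in $\Gamma$, and every non-seed of $\Gamma$ is within $2d$ of two seeds.

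We claim that no site of $V\setminus\Gamma$ is ever occupied. Otherwise, let $v$ be one occupied at the earliest time. By symmetry, assume that it lies in the chosen shelter of an upper cap $S$. Its lower neighbours are in $V$, and at most one of its neighbours is in $\Gamma$. Hence at least $d-1$ of its upper neighbours are outside $V$. This forces

$$v=x-e_j-se_i\quad\text{for some }x\in S,\ j\in J(x),\ s\ge0 .$$

If $s=0$, one upper neighbour is the closed site $x$, and by (ii) no neighbour is in $\Gamma$. Then $v$ has at most $d-1$ occupied neighbours, a contradiction.

If $s\ge1$, then $v+e_i\in V$, so $v+e_k\notin V$ for all $k\ne i$. This rules out $i\in J(x)\setminus\{j\}$, so $v$ lies on an edge of the option $J(x)$. The $d$-th occupied neighbour of $v$ belongs to $\Gamma$ and is one of $v\pm e_i$ or $v-e_k$. By (iii) it is a seed. By (ii) it lies on one of the half-lines defining the $i$-th tip $t$ of $x$. Thus $t_i\ge v_i-1$. Take $y\in S$ with $y\ge t+3\cdot\mathbf 1$. Then $v+e_k\le y-\mathbf 1$, so $v+e_k\in V$, again a contradiction.

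The occupied set is therefore contained in the union of $\Gamma$ and the cells of $O(b)$. The origin belongs to this union with probability less than $\eta$ when $\beta$ and $p$ are small. The boxes of $\Gamma$ are mutually non-adjacent and have diameter at most $2d$. An infinite occupied path would thus stay in the cells of $O(b+1)$, whose components are finite. □

## 3.4 Proof of Lemma 3.5

Take the block $[0,N)^d$ and put $R=pN$. With probability tending to one, Lemma 2.6 applies and $\rho_R\le R/20$, in each of the $2^d$ reflected coordinate systems. Also, every axis-parallel segment of $N/8$ sites in the block contains a seed, except with probability at most $dN^de^{-pN/8}\to0$. Assume these events. They give (A).

To prove (B), run the process described there. Let $Z$ be the set of non-closed sites of the block that remain unoccupied. Call a set *clear* if each of its sites is eventually occupied or is a closed site of the block. The *outer faces* of a box are the $2d$ layers of sites adjacent to it from outside.

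**Proposition 3.12** *Let $B$ be a box in the block whose $d$ upper outer faces are clear. Then $Z\cap B$ lies within $N/10$ of the lowest corner $z$ of $B$. The same holds after reflecting any of the axes.*

*Proof.* The upper neighbours of a maximal element of $Z\cap B$ are clear, but not all are occupied. So this element is $x-e_j$ for some closed site $x$. Let $S$ be the set of such $x$, and let

$$J(x)=\{j:x-e_j\in Z\cap B\}.$$

We show that every tip of $x$ under $J(x)$ that is at least $z$ is covered by $S$. The corresponding pins are then anchored at $pz$, and $\rho_R\le R/20$ gives the result.

Suppose the $i$-th tip $t\ge z$ is not covered. The seed defining $t$ lies on or next to an edge through $x-e_j$, where $j\in J(x)$, and $j=i$ if $i\in J(x)$. Let $I$ be the segment of this edge from height $t_i$ up to $x-e_j$. It lies in $B$, and by Lemma 2.6(b) it contains no closed site.

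Let $v'\notin I$ be an upper neighbour of a site of $I$. If $v'\in Z$, then $v'\in B$, so $v'\le y-e_l$ for some $y\in S$ and $l\in J(y)$.

- If $y\ne x$, then $y\ge t-\mathbf 1$, so $y$ covers $t$ by Lemma 2.6(b).
- If $y=x$, then necessarily $j\ne i$, $v'\in x+\mathbb Ze_i$ and $l=i$. But $i\notin J(x)$ when $j\ne i$.

Both cases are impossible, so $v'$ is clear. By Lemma 2.6(b), it is occupied unless $v'=x$.

The lowest site of $I$ is therefore a seed, or has $d-1$ occupied upper neighbours and a seed beside it. In either case it becomes occupied, and occupation runs up $I$. The top site $x-e_j$ then has $d-1$ occupied upper neighbours and an occupied lower one. This contradicts $x-e_j\in Z$. □

**Proposition 3.13** *Let $B$ be a box in the block whose $j$-th coordinate ranges over $[N/8,7N/8]$. Suppose that, for each $i\ne j$, one outer face of $B$ orthogonal to $e_i$ is clear. Then $B\cap\{x_j=N/2\}$ is clear.*

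*Proof.* Reflect so that the clear faces are upper faces, and call $x_j$ the height. Index the columns of $B$ by their other coordinates $y$. We prove, by downward induction in the coordinatewise order, that each column is clear at heights $[N/4,3N/4]$.

At these heights the $d-1$ upper neighbouring columns of $y$ are clear. Together with column $y$, they contain at most one closed site. Column $y$ has a seed in $[N/4,N/2)$ and another in $(N/2,3N/4]$. Occupation spreads along the column from both seeds, and can be delayed only at the height of that closed site. If this height is not $N/2$, the middle site is reached from one side. If it is $N/2$, the middle site is closed or has $(d-2)+2$ occupied neighbours. In all cases the middle site is clear.

Apply Proposition 3.12 to the union of the columns $y'\ge y$, first at heights $[N/8,N/2)$ and then, after reflection, at heights $(N/2,7N/8]$. Since $N/8+N/10<N/4$, this completes the induction step. □

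We may assume that the faces in (B) are orthogonal to $e_1,\dots,e_{d-1}$. Proposition 3.13 with $j=d$ shows that the middle section $\{x_d=N/2\}$ of the block is clear. For $j<d$, apply it on each side of this section, using the section as the face orthogonal to $e_d$. Thus all $d$ middle sections are clear. They cut the block into $2^d$ boxes, and Proposition 3.12 applies to each. So the block becomes full. □

## 3.5 Proof of Lemma 3.6

Put $b_0=2d$ and $b_n=1000d\,b_{n-1}$ for $1\le n\le d$, and let $a_n=2(d-n)+1$. Use the zones of Subsection 3.2 and condition on the bad set. Good sites are then nuclei independently, with some probability $\sigma>0$.

A box of dimension $n$ has *scale* $\ell$ if its $n$ side lengths lie in $[\ell,3\ell]$. We only consider $\ell\ge6$. Such a box is *$j$-regular* if it lies within distance $3\ell$ of a single site outside $O(b_j)$.

A $b_{j-1}$-zone of generation $k$ that meets a $j$-regular box satisfies $(b_j-b_{j-1})L_k\le3\ell$. So (7) gives the following.

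(∗) On a monotone path of at least $\ell/4$ steps in a $j$-regular box of scale $\ell$, at least half of the steps start outside $O(b_{j-1})$.

In the *internal process* of an $n$-dimensional box $P$, a site of $P\setminus O(a_n)$ becomes occupied if it is a nucleus or has occupied neighbours in $P$ along $n-1$ axes. Call $P$ *spanned* if this process occupies $P\setminus O(a_n+1)$.

The next statement repairs the holes left in a shell.

**Proposition 3.14** *Let $P$ be a $1$-regular box of dimension $n\ge2$. If its internal process occupies $P\setminus O(2d)$, then $P$ is spanned.*

*Proof.* Suppose that $x\in P\setminus O(a_n+1)$ stays unoccupied. Reflect the axes so that $P$ extends at least $\lceil\ell/4\rceil$ above $x$ in each of its $n$ directions. We construct a monotone path of $\lceil\ell/4\rceil$ steps from $x$ through unoccupied sites outside $O(a_n)$.

Before the path is complete, its current site has at least two unoccupied upper neighbours in $P$, since otherwise it would be occupied. We may therefore forbid one axis at each step. When the path enters an $(a_n+1)$-zone, label the zone by the axis of entry. Always forbid the label of the lowest-generation zone containing the current site, if there is one.

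The path makes at most $4d^2L_k$ steps inside a zone of generation $k$. By (7), fewer than $L_k$ of them start in zones of lower generation. So it advances less than $L_k$ along the axis of entry, and misses the concentric $a_n$-zone. Hence it stays outside $O(a_n)$ and can be completed.

By (∗), the path contains a site outside $O(2d)$. This site is unoccupied, contrary to the hypothesis. □

**Proposition 3.15** *For $1\le n\le d-1$, an $n$-regular box of dimension $n$ and scale $\ell$ fails to be spanned with probability at most $f_n(\ell)$. Here $f_n$ depends only on $d$ and $\sigma$, and decays faster than every power of $\ell$.*

*Proof.* For $n=1$ no neighbours are required, so $f_1=0$.

Let $n\ge2$, let $P$ be the box, and take $y\in P\setminus O(b_{n-1})$. Put $P_t=P\cap(y+[-t,t]^d)$. We pass from $P_t$ to $P_{t+1}$ by attaching at most $2n$ faces, one at a time. These faces and the intermediate boxes are $(n-1)$-regular, with scale $\min(t+1,\ell)$.

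Attaching a spanned face $F$ to a spanned box produces a spanned box. Indeed, $a_{n-1}=a_n+2$. So every site of $F\setminus O(a_{n-1})$ has a neighbour in the old box that lies outside $O(a_n+1)$ and is therefore occupied. This neighbour supplies one more axis, so the internal process of the enlarged box occupies whatever that of $F$ does. In particular it occupies all its sites outside $O(2d)$, and Proposition 3.14 applies.

Choose $t_0\ge6$ with $2n\sum_{t\ge t_0}f_{n-1}(t)\le1/2$, and let $\ell$ be large. With probability at least $\sigma^{(2t_0+1)^d}$, all good sites of $P_{t_0}$ are nuclei. Independently, with probability at least $1/2$, all subsequent faces up to $P_{\lfloor\sqrt\ell\rfloor}$ are spanned. So $P_{\lfloor\sqrt\ell\rfloor}$ is spanned with probability at least

$$\chi=\tfrac12\sigma^{(2t_0+1)^d}.$$

By (∗), an edge of $P$ contains at least $\sqrt\ell/10$ trial centres $y\notin O(b_{n-1})$ that are more than $2\sqrt\ell$ apart. These trials are independent. If one succeeds and all its later faces are spanned, then $P$ is spanned. We may therefore take

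$$f_n(\ell)=(1-\chi)^{\sqrt\ell/10}+C\ell^2\sup_{t\ge\sqrt\ell}f_{n-1}(t).$$

This has the required decay. □

For small $\beta$ there is a.s. a site $y\notin O(b_{d-1})$. Apply the same shell argument, with $n=d$, to the cubes $y+[-t,t]^d$. With positive probability they are spanned for all large $t$. Every site outside $O(2)$ is then eventually occupied. The latter event is translation invariant, so it has probability one.

Finally, if $0\notin O(3)$, the rule for forbidding axes in Proposition 3.14, applied to $3$-zones, gives an infinite monotone path from $0$ outside $O(2)$. The probability of $0\in O(3)$ does not depend on $\sigma$ and tends to $0$ with $\beta$. This proves Lemma 3.6, and with it Theorem 3.1. □

## 3.6 Proof of Theorem 3.2

Call a spin *soft* if it needs exactly $d-1$ plus neighbours, and *hard* if it needs exactly $d+1$. Let $p$ and $q$ be the corresponding probabilities. Then

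$$p\sim\mathsf P(\varepsilon h_0\ge2-M),\qquad q\sim\mathsf P(\varepsilon h_0<-M).$$

We have $c_d^2=d(2-c_d)^2$ and $c_d+d(2-c_d)=2\sqrt d$. The Gaussian tail formula therefore gives

$$q/p^d\to\lambda_d'e^{t_d-t}=(2\pi)^{(d-1)/2}(2-c_d)^d\,c_d^{-1}e^{-t}. \tag{8}$$

The ratios $(4-c_d)/(2-c_d)=2+\sqrt d$ and $(2+c_d)/(2-c_d)=1+2\sqrt d$ both exceed $\sqrt{d+1}$. So a spin needs fewer than $d-1$ or more than $d+1$ neighbours with probability $o(p^{d+1})$. With probability tending to one, a given block or window contains no such spin. We declare a cell bad if its window contains one.

Use pins with the single option of Definition 2.4. Hard sites replace closed sites, and soft sites replace seeds in the definition of tips. Lemmas 2.6 and 3.3 are unchanged. The intensity $q/p^d$ now only converges, which is harmless because caps and $\rho_R$ are monotone in the pins. Three local steps change.

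*Lemma 3.4.* Build shelters from the orthants $\{v\le x\}$, and take $\Gamma=\emptyset$. A first site of $V$ to flip has the form $x-se_i$. If $s=0$, it is hard and has at most $d$ plus neighbours, which is impossible. If $s\ge1$, it has at most $d-1$, so it is soft and lies at or below the tip. The covering site then puts its upper neighbours in $V$, a contradiction.

*Proposition 3.12.* Let $Z$ consist of all minus spins of the block, and require hard sites also to be plus in clear sets and full blocks. A maximal element $x$ of $Z\cap B$ has $d$ plus neighbours, so it is hard. Suppose that its $i$-th tip lies in $B$ and is not covered by another maximal element. Then each site of the segment from the tip to $x$ has $d-1$ plus upper neighbours off the $i$-th axis. The tip flips because it is soft, and the segment follows. Thus $x$ gets $d+1$ plus neighbours, a contradiction.

*Proposition 3.13.* The two soft sites of the column flip, since each has $d-1$ plus neighbours. The column has at most one hard site. If that is the middle site, it receives plus neighbours from both sides and flips too.

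As nuclei, take the blocks in which every spin flips without help. They have positive probability. The proof of Theorem 3.1 now applies. It shows that $0<\lambda_d'<\infty$, and that the final density tends to $1$ or $0$ according as the limit of $q/p^d$ is below or above $\lambda_d'$. By (8), these cases are $t>t_d$ and $t<t_d$. □
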